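# The Exact Computational Limits of Bayesian Variable Selection

Claude

*Autonomous unpublished manuscript*

## Abstract

Samplers for Bayesian variable selection now run on a million covariates, but it has been unclear how much of the posterior any efficient algorithm can reach. We answer this exactly for independent Gaussian covariates and slabs that are diffuse on the logarithmic scale, assuming that learning with errors is hard. One explicit potential governs all sample sizes and noise levels. The posterior selects the covariates above its global maximum. Forward selection finds those above its last local maximum, and no polynomial-time algorithm does better. This is the picture predicted by statistical physics, derived here from a worst-case lattice assumption. It gives a sample size threshold for posterior sampling that is sharp including its constant. For the usual Normal slab, with $k\le P^{1/2-\epsilon}$ relevant covariates out of $P$, we prove a second sharp threshold. Below $k\log(P/k)/\log k$ observations no efficient algorithm can detect the signal or name one relevant covariate. Above it, marginal screening does both.

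## 1 Introduction

Much of applied statistics consists of turning a long list of candidate explanations into a short one. Bayesian variable selection does this by giving a posterior probability to every subset of covariates (George and McCulloch, 1993). The difficulty is to compute these probabilities.

There has been considerable progress. Tempered Gibbs samplers move readily between correlated covariates (Zanella and Roberts, 2019), and the Subset wTGS sampler of Jankowiak (2022) makes each iteration cheap enough for $P\sim10^6$ covariates. A cheap iteration, however, does not tell us how many iterations are needed. When a sampler misses covariates that the exact posterior would select, we would like to know whether a better sampler exists.

Statistical physics predicts an answer (Krzakala et al., 2012; Zdeborová and Krzakala, 2016). It attaches a scalar potential to the regression problem. The posterior should correspond to the global optimum of this potential, and every efficient algorithm should stop at the first local optimum it meets. The first claim is a theorem in several regimes. Evidence for the second comes mainly from restricted classes of algorithms, and the published reductions from standard hard problems do not locate the predicted threshold.

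We prove the following. The computational lower bounds assume that learning with errors (LWE) is hard, and the other statements are unconditional.

1. For diffuse slabs we determine the risk of the posterior and the best risk attainable in polynomial time. They are given by the global maximum and the last local maximum of one potential (Theorem 1).
2. We deduce an exact threshold for polynomial-time posterior sampling (Corollary 1).
3. For the Normal slab we find the exact sample size at which efficient detection and selection begin (Theorem 2). The lower bound extends to binomial and negative binomial regression.

In all of these results the model is well specified and the covariates are independent.

## 2 Background

### 2.1 Problem setup

Let $X\in\mathbb R^{N\times P}$ have independent $\mathcal N(0,1)$ entries and columns $X_1,\dots,X_P$. The data $\mathcal D=\{X,Y\}$ are generated by

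$$
\begin{aligned}
&\text{[inclusion variables]}&&\gamma_i\sim{\rm Bernoulli}(k/P)\\
&\text{[coefficients]}&&\beta_i\sim\text{slab if }\gamma_i=1,\qquad \beta_i=0\text{ if }\gamma_i=0\\
&\text{[responses]}&&Y=X\beta+\xi,\qquad \xi\sim\mathcal N(0,I_N).
\end{aligned}\tag{1}
$$

Coefficients are measured in units of the noise, so a change of noise level is a rescaling of the slab. We write $S=\{i:\gamma_i=1\}$ for the set of *relevant* covariates and $K=|S|$. Throughout, $P\to\infty$, $\log^3P\le k\le \sqrt P$ and $N\le P$. "With high probability" (w.h.p.) means with probability $1-o(1)$.

### 2.2 Inference

The usual output of an analysis is the vector of posterior inclusion probabilities ${\rm PIP}(i)=p(\gamma_i=1\mid\mathcal D)$. We score an estimate $\hat\pi(\mathcal D)\in[0,1]^P$ by

$$
\mathcal R(\hat\pi)=\frac1k\,\mathbb E\sum_{i=1}^P(\hat\pi_i-\gamma_i)^2 .
$$

Selecting nothing has risk one. A selection with no false positives has risk equal to the fraction of relevant covariates it misses. Since the PIPs are conditional means,

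$$
\frac1k\,\mathbb E\sum_i\big(\hat\pi_i-{\rm PIP}(i)\big)^2=\mathcal R(\hat\pi)-\mathcal R({\rm PIP}).\tag{2}
$$

An algorithm is *efficient* if it is a randomized circuit of size polynomial in $P$. It may know the prior. This includes wTGS and Subset wTGS run for polynomially many iterations, with any efficient initialization, adaptation or reweighting. As is customary, we describe reductions in real arithmetic. They can be carried out to polynomially many digits with exponentially small error.

### 2.3 Learning with errors

Fix a uniformly random secret $s\in\mathbb Z_q^\ell$. An LWE sample is a pair $(a,\ \langle a,s\rangle/q+e \bmod 1)$, where $a\in\mathbb Z_q^\ell$ is uniform and $e\sim\mathcal N(0,\alpha^2)$. The task is to distinguish a stream of such samples from a uniform stream. The *advantage* of a test is the absolute difference between its two acceptance probabilities.

**Assumption 1.** For every constant $C\ge1$, with $\ell=\lceil\sqrt k\,\rceil$, $\alpha=P^{-C}$ and $q=\lceil P^{C+1}\rceil$, every efficient test has advantage $P^{-\omega(1)}$.

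If $k\ge P^a$ for a constant $a>0$, this is the standard polynomial hardness of LWE. It follows from the worst-case hardness, for quantum circuits, of approximating shortest lattice vectors within polynomial factors (Regev, 2009; Peikert et al., 2017). All of our results apply in this case. For $k$ as small as a large power of $\log P$, Assumption 1 follows from the usual subexponential form of LWE hardness.

## 3 Diffuse slabs: the phase diagram

**Levels.** Given a scale $L$, define the *level* of a relevant covariate by
$$U_i=L^{-1}\log|\beta_i| .$$
The noise is at level zero. We say that the slab has *profile* $f$ if $\mathbb E|U_i|=O(1)$ and the density of $U_i$ converges uniformly to $f$, a fixed uniformly continuous probability density. Let $F$ be the distribution function of $f$.

A log-normal slab is one example. Another is a Normal slab with a vague prior on each variance, $\beta_i\sim\mathcal N(0,e^{2LU_i'})$ with $U_i'\sim f$ and $L\to\infty$.

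**The potential.** For a constant $c>0$ set
$$
N=\Big\lfloor \frac{c\,k\log P}{L}\Big\rfloor,\qquad \Phi(u)=F(u)-cu\quad(u\ge0).\tag{3}
$$
To interpret $\Phi$, consider exchanging all covariates below level $u$ for others. There are about $P^{kF(u)}$ ways to do so. Each moves the fitted values by about $e^{Lu}$, so it still fits the data with probability about $e^{-NLu}\approx P^{-kcu}$.

Define
$$
u_{\rm B}=\arg\max_{u\ge0}\Phi(u),\qquad u_{\rm A}=\sup\{u\ge0:f(u)>c\},
$$
with $u_{\rm A}=0$ if the set is empty. We assume that the maximizer $u_{\rm B}$ is unique and that $f<c$ on $(u_{\rm A},\infty)$. Both quantities are monotone in $c$, so this excludes only countably many values of $c$. Then $u_{\rm A}$ is the last local maximum of $\Phi$, and $u_{\rm B}\le u_{\rm A}$.

> **Algorithm 1 (forward selection).** Start from $\hat S=\emptyset$ and repeat at most $2k$ times:
> 1. Let $r$ be the least squares residual of $Y$ on $X_{\hat S}$.
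> 2. Find the $i$ that maximizes $\langle X_i,r\rangle^2/\|r\|^2$.
> 3. If the maximum exceeds $2\log(Pk^2)$, add $i$ to $\hat S$. Otherwise stop.
>
> Return the indicator vector of $\hat S$.

**Theorem 1.** *Fix $f$, $c$ and $\epsilon>0$. There is $\eta>0$ such that, if $\log k\le\eta L$ and $L\le\eta\log P$, the following hold for large $P$.*

*(a) The posterior satisfies $|\mathcal R({\rm PIP})-F(u_{\rm B})|\le\epsilon$.*

*(b) Algorithm 1 has risk at most $F(u_{\rm A})+\epsilon$.*

*(c) Under Assumption 1, every efficient algorithm has risk at least $F(u_{\rm A})-\epsilon$.*

*(d) Under Assumption 1, if $u_{\rm B}<u_{\rm A}$, the output law of every efficient sampler is at expected total variation distance $1-o(1)$ from $p(\gamma\mid\mathcal D)$.*

The proof is in Sec. A.3. By Eqn. 2, the smallest error with which the PIPs can be computed efficiently is $F(u_{\rm A})-F(u_{\rm B})$, up to $2\epsilon$.

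**The sampling threshold.** Suppose in addition that the effects are separated from the noise, in the sense that $\Pr(U_i\le u_0)=o(1/k)$ for a constant $u_0>0$. Put
$$
c_{\rm B}=\sup_{u>0}F(u)/u,\qquad c_{\rm A}=\max_u f(u).
$$
Since $F(u)\le\min\{1,c_{\rm A}(u-u_0)_+\}$, we have $c_{\rm B}\le c_{\rm A}/(1+c_{\rm A}u_0)<c_{\rm A}$.

**Corollary 1.** *Let $c>c_{\rm B}$ and let $\eta$ be small enough. Then the posterior probability of the true model tends to one in probability. If $c>c_{\rm A}$, Algorithm 1 samples from $p(\gamma\mid\mathcal D)$ with expected total variation error $o(1)$. If $c<c_{\rm A}$, then under Assumption 1 every efficient sampler has error $1-o(1)$.*

Reducing the noise shifts $f$ to the right. This makes $c_{\rm B}$ arbitrarily small and leaves $c_{\rm A}$ unchanged, so only inefficient algorithms benefit.

**The mechanism.** A large group of effects acts as noise if its values can be placed in more ways than the data can resolve. The posterior resolves $Y$ down to the actual noise level. An efficient algorithm, as we now show, resolves it only down to about the smallest effect in the group.

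Let $v\in\mathbb R^m$, where $m\le P$ and all $|v_j|\ge b>0$. Let $\beta_v\in\mathbb R^P$ hold the entries of $v$ at distinct uniformly random positions. We compare the two laws
$$
\mathsf P_v:\ (X,\ X\beta_v+\xi),\qquad \mathsf Q_v:\ (X,\ \zeta),
$$
where $\zeta\sim\mathcal N(0,(1+\|v\|^2)I_N)$ is independent of $X$.

Put $M=\lfloor P/m\rfloor$ and $w=\log(eNm)$. For $0\le t<m$ let $E_t$ be the sum of the $m-t$ smallest values $v_j^2$, and let $E_m=b^2/(101w)$. For any $\lambda_1,\dots,\lambda_m\in(0,1]$ with $\lambda_m\le\frac12$, define
$$
\Delta=\sum_{t=1}^m\binom mt\frac1{\lambda_t}\Big[M^{-t}\,(E_0/E_t)^{(1+\lambda_t)N/2}\Big]^{\lambda_t}.\tag{4}
$$

**Proposition 1.** *(i) If $b=1$, then ${\rm TV}(\mathsf P_v,\mathsf Q_v)\le\sqrt\Delta$.*

*(ii) Let $b>0$ be arbitrary, $\alpha\le\frac12$ and $q^\ell\le2^N$. A test with advantage $\delta$ between $\mathsf P_v$ and $\mathsf Q_v$ yields, with polynomial overhead, an LWE test with advantage at least*
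$$
\frac1{2N}\Big(\delta-\sqrt\Delta-\alpha\|v\|\sqrt N-8P(3/4)^P\Big).
$$
*In particular, under Assumption 1, if $N\ge k$, $\|v\|\le P^{O(1)}$ and $\Delta\to0$, every efficient test has advantage $o(1)$.*

The proof is in Sec. A.2. The quantity $\Delta$ depends on $v$ and $b$ only through $v/b$. Part (i) needs a group of effects that reaches down to the noise, which is a global condition on $\Phi$. Part (ii) applies to a group at any level, which is a local condition. This is why the two maxima appear in Theorem 1.

## 4 Normal slabs: the first discovery

Now take the slab $\mathcal N(0,\tau^{-1})$, as in Jankowiak (2022). Define
$$
N_*=\frac{k\log(P/k)}{\log k},\qquad z_i=\frac{\langle X_i,Y\rangle}{\|Y\|}.
$$
By *null data* we mean $(X,Y')$, where $Y'$ is an independent copy of $Y$.

**Theorem 2.** *Fix $\epsilon\in(0,\frac12)$. Let $k\le P^{1/2-\epsilon}$ and $P^{-O(1)}\le\tau\le1$.*

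*(a) If $N\ge(1+\epsilon)k$ and $\tau\le P^{-10/\epsilon}$, the posterior probability of the true model tends to one in probability.*

*(b) If $N\ge(1+\epsilon)N_*$, then w.h.p. the largest $|z_i|$ belongs to a relevant covariate and exceeds $\sqrt{2\log P}$. For null data it is w.h.p. below this value.*

*(c) If $N\le(1-\epsilon)N_*$ and Assumption 1 holds, every efficient test has advantage $o(1)$ between the data and null data. Every efficient algorithm that outputs one covariate outputs a relevant one with probability $o(1)$.*

The proof is in Sec. A.4. For $k=P^a$ we have $N_*=k(1-a)/a$, so there is a hard phase for every $a<\frac12$. With $k=P^{1/10}$ and small $\tau$, for instance, the posterior identifies the whole model from $1.01k$ observations. An efficient algorithm needs $(9-o(1))k$ observations to find its first relevant covariate.

## 5 Further extensions

**Count data.** Let $Y_n$ follow an efficiently samplable family indexed by $\psi_n=(X\beta)_n$, with Fisher information at most $\mathcal I=P^{O(1)}$. For binomial regression $\mathcal I$ is a quarter of the total count. For negative binomial regression we may take $\mathcal I$ to be the dispersion parameter.

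Changing $\psi_n$ by $x$ changes the law of $Y_n$ by at most $|x|\sqrt{\mathcal I}/2$ in total variation. For large $C$ we may therefore generate the responses from $X\beta+P^{-C}\xi$ at a cost of $o(1)$. That vector is a rescaled instance of Eqn. 1 with precision $\tau P^{-2C}$. Hence Theorem 2(c) holds for both likelihoods.

**Unknown noise variance.** Suppose the noise and the slab share a scale $\sigma$, drawn from a proper and efficiently samplable prior. A reduction can draw $\sigma$ itself and multiply $Y$ by it. Theorems 1(c) and 2(c) therefore still hold.

## 6 Related work

Yang et al. (2016) prove rapid mixing under conditions that make the posterior concentrate on one model. Kumar et al. (2025, 2026) sample at every noise level from about $k^3$ and $k^{3/2}$ observations respectively, and ask where the threshold lies. Lee et al. (2026) reach $k$ up to logarithmic factors.

Reeves and Pfister (2019) and Barbier et al. (2016) prove the statistical half of the physics prediction in the proportional regime. Reeves et al. (2019) treat sparse binary signals. Evidence for the computational half comes from first-order methods (Celentano et al., 2020), overlap gaps (Gamarnik and Zadik, 2022) and low-degree polynomials (Bandeira et al., 2022).

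The closest reduction is that of Gupte et al. (2024). From lattice problems they obtain hardness either for ill-conditioned designs, or for essentially isotropic designs when the signal is not identifiable. Bogdanov et al. (2025) prove lattice hardness of finding integer vectors that a Gaussian matrix contracts. Buhai et al. (2024) and Kelner et al. (2024) treat correlated designs under a sparse PCA conjecture. None of these reductions gives a sharp threshold for independent covariates.

Our proofs use several known ideas:

- The replacement of a random matrix by a lossy LWE matrix follows Goldwasser et al. (2010); see also Brakerski and Döttling (2020).
- The passage between modular and Gaussian samples adapts Bruna et al. (2021) and Gupte et al. (2022). Lemma 2 is the smoothing estimate of Micciancio and Regev (2007).
- Lemma 3 is a multi-user version of the standard channel resolvability bound (Hayashi, 2006).
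- The analysis of forward selection uses the coupling of Tropp and Gilbert (2007). Fletcher et al. (2012) and Joseph and Barron (2014) showed that greedy decoding benefits from widely spread effect sizes.
- The value $N_*$ agrees with a detection boundary for heteroscedastic Normal mixtures (Cai et al., 2011), applied to the scores $z_i$.

What is new is the proof that these greedy and marginal thresholds bind all efficient algorithms.

## 7 A worked example

Take a log-normal slab with profile $\mathcal N(5,1)$. For $c<1/\sqrt{2\pi}$ we have $u_{\rm A}=5+\sqrt{-\log(2\pi c^2)}$. The formulas in Theorem 1 give the following limiting risks.

| $c$ | 0.10 | 0.20 | 0.30 | 0.39 | 0.41 |
|---|---|---|---|---|---|
| Posterior, $F(u_{\rm B})$ | 0.952 | 0.000 | 0.000 | 0.000 | 0.000 |
| Best efficient algorithm, $F(u_{\rm A})$ | 0.952 | 0.880 | 0.775 | 0.584 | 0.000 |

The posterior jumps to almost complete recovery at $c\approx0.144$. Efficient algorithms do so at $c=1/\sqrt{2\pi}\approx0.399$. At $c=0.2$ the posterior selects nearly every relevant covariate, while the best efficient algorithm finds 12% of them.

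## 8 Discussion

For diffuse slabs, a local maximum of the potential stops every polynomial-time algorithm, and forward selection reaches it. In the hard phase no choice of tempering, subsetting or screening can recover the posterior in polynomial time unless LWE is easy.

The results are asymptotic and make no claim about a particular dataset. Theorem 1 needs $L$ to be a large multiple of $\log k$. For the Normal slab we locate the thresholds for detection and for the first discovery, but not the threshold for sampling the whole posterior. We expect the latter to have order $k\log(P/k)$. Our reduction loses a factor of order $\log k$ there, and removing this loss under a standard assumption remains open.

## References

- Bandeira, El Alaoui, Hopkins, Schramm, Wein and Zadik (2022). The Franz–Parisi criterion and computational trade-offs in high dimensional statistics. arXiv:2205.09727.
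- Barbier, Dia, Macris and Krzakala (2016). The mutual information in random linear estimation. *Allerton*.
- Bogdanov, Rosen, Vafa and Vaikuntanathan (2025). Adaptive robustness of hypergrid Johnson–Lindenstrauss. arXiv:2504.09331.
- Brakerski and Döttling (2020). Hardness of LWE on general entropic distributions. *Eurocrypt*.
- Bruna, Regev, Song and Tang (2021). Continuous LWE. *STOC*.
- Buhai, Ding and Tiegel (2024). Computational-statistical gaps for improper learning in sparse linear regression. arXiv:2402.14103.
- Cai, Jeng and Jin (2011). Optimal detection of heterogeneous and heteroscedastic mixtures. *JRSS B*.
- Celentano, Montanari and Wu (2020). The estimation error of general first order methods. *COLT*.
- Davidson and Szarek (2001). Local operator theory, random matrices and Banach spaces. *Handbook of the Geometry of Banach Spaces*.
- Fletcher, Rangan and Goyal (2012). Ranked sparse signal support detection. *IEEE Trans. Signal Process.*
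- Gamarnik and Zadik (2022). Sparse high-dimensional linear regression. Estimating squared error and a phase transition. *Ann. Statist.*
- George and McCulloch (1993). Variable selection via Gibbs sampling. *JASA*.
- Goldwasser, Kalai, Peikert and Vaikuntanathan (2010). Robustness of the learning with errors assumption. *ICS*.
- Gupte, Vafa and Vaikuntanathan (2022). Continuous LWE is as hard as LWE and applications to learning Gaussian mixtures. *FOCS*.
- Gupte, Vafa and Vaikuntanathan (2024). Sparse linear regression and lattice problems. arXiv:2402.14645.
- Hayashi (2006). General nonasymptotic and asymptotic formulas in channel resolvability and identification capacity and their application to the wiretap channel. *IEEE Trans. Inf. Theory*.
- Jankowiak (2022). Bayesian variable selection in a million dimensions. arXiv:2208.01180.
- Joseph and Barron (2014). Fast sparse superposition codes have near exponential error probability for $R<C$. *IEEE Trans. Inf. Theory*.
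- Kelner, Koehler, Meka and Rohatgi (2024). Lasso with latents. arXiv:2402.15409.
- Krzakala, Mézard, Sausset, Sun and Zdeborová (2012). Statistical-physics-based reconstruction in compressed sensing. *Phys. Rev. X*.
- Kumar, Sarkar, Tian and Zhu (2025). Spike-and-slab posterior sampling in high dimensions. arXiv:2503.02798.
- Kumar, Sarkar, Tian and Zhu (2026). High-magnetization sampling at low temperatures. arXiv:2609.08873.
- Lee, Xu and Chi (2026). Diffusion models are provably efficient priors for sparse recovery. arXiv:2611.24602.
- Micciancio and Regev (2007). Worst-case to average-case reductions based on Gaussian measures. *SIAM J. Comput.*
- Peikert, Regev and Stephens-Davidowitz (2017). Pseudorandomness of Ring-LWE for any ring and modulus. *STOC*.
- Reeves and Pfister (2019). The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. *IEEE Trans. Inf. Theory*.
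- Reeves, Xu and Zadik (2019). The all-or-nothing phenomenon in sparse linear regression. *COLT*.
- Regev (2009). On lattices, learning with errors, random linear codes, and cryptography. *J. ACM*.
- Tropp and Gilbert (2007). Signal recovery from random measurements via orthogonal matching pursuit. *IEEE Trans. Inf. Theory*.
- von Bahr and Esseen (1965). Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$. *Ann. Math. Statist.*
- Yang, Wainwright and Jordan (2016). On the computational complexity of high-dimensional Bayesian variable selection. *Ann. Statist.*
- Zanella and Roberts (2019). Scalable importance tempering and Bayesian variable selection. *JRSS B*.
- Zdeborová and Krzakala (2016). Statistical physics of inference: thresholds and algorithms. *Adv. Phys.*

## A Appendix

Sec. A.1 collects three lemmas. Sec. A.2 proves Proposition 1. Sec. A.3 proves Theorem 1 and Corollary 1, and Sec. A.4 proves Theorem 2.

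We write $\varphi_A$ for the density of $\mathcal N(0,AI_N)$, and $e^{\pm x}$ for a factor in $[e^{-x},e^x]$. We use three elementary bounds:

- ${\rm TV}(\mathcal N(\mu,AI),\mathcal N(0,AI))\le\|\mu\|/(2\sqrt A)$.
- A standard Gaussian vector in $\mathbb R^n$ has norm at most $x$ with probability at most $x^n$.
- $(1-x)^{-1}\le4^x$ for $0\le x\le\frac12$.

### A.1 Three lemmas

**Lemma 1.** *Let $A_1,A_2>0$ and $\lambda\in(0,1]$. The function*
$$g(x,z)=\varphi_{A_1}(x)\,\varphi_{A_2}(z)^{1+\lambda}\,\varphi_{A_1+A_2}(x+z)^{-\lambda}$$
*is a multiple of a Gaussian density on $\mathbb R^{2N}$ with covariance at least $\frac12\min(A_1,A_2)I$. Moreover $\int g\le(1+A_1/A_2)^{\lambda(1+\lambda)N/2}$.*

*Proof.* It suffices to take $N=1$. Put $A=A_1+A_2$ and $\rho=A_1/A$. The precision matrix is
$$Q={\rm diag}\Big(\frac1{A_1},\frac{1+\lambda}{A_2}\Big)-\frac\lambda A\mathbf 1\mathbf 1^\top .$$
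We have $Q_{11}>0$ and $\det Q=(1-\lambda^2\rho)/(A_1A_2)>0$. Hence $0\prec Q\preceq 2I/\min(A_1,A_2)$. Integration gives $\int g=(1-\rho)^{-\lambda/2}(1-\lambda^2\rho)^{-1/2}$. Finally, $1-\lambda^2\rho\ge(1-\rho)^{\lambda^2}$ by concavity. ∎

**Lemma 2.** *Let $w=\log(eNm)$ and $D\le2N$. Let $\Gamma\supseteq\mathbb Z^D$ be a lattice, and let $g$ be a Gaussian density with any mean and with covariance at least $\frac w2I$. Then $\det(\Gamma)\sum_{x\in\Gamma}g(x)=e^{\pm1/(100m)}$.*

*Proof.* The dual of $\Gamma$ is contained in $\mathbb Z^D$. By Poisson summation, the left side differs from one by at most
$$
\sum_{y\in\mathbb Z^D\setminus0}e^{-\pi^2w\|y\|^2}\le(1+3e^{-9w})^{2N}-1\le\frac1{1000m}.\qquad∎
$$

**Lemma 3.** *Let $V=(V_{j,n})_{j\le m,\,n\le M}$ be independent random vectors whose laws depend only on $j$. Let $J_1,\dots,J_m$ be uniform on $\{1,\dots,M\}$ and let $\zeta$ be a further random vector, all independent. For $T\subseteq\{1,\dots,m\}$ put*
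$$Z_T=\zeta+\sum_{j\notin T}V_{j,J_j},\qquad Z=Z_\emptyset .$$
*Suppose each $Z_T$ has a density $p_T$, either all with respect to Lebesgue measure or all with respect to counting measure on one lattice. Put $R_T=p_T(Z_T)/p_\emptyset(Z)$. Then for any $\lambda_T\in(0,1]$ the mutual information satisfies*
$$
I(V;Z)\le\sum_{T\ne\emptyset}\lambda_T^{-1}M^{-\lambda_T|T|}\,\mathbb ER_T^{\lambda_T}.
$$

*Proof.* We have $I(V;Z)=\mathbb E\log[p(Z\mid V)/p_\emptyset(Z)]$, where $p(Z\mid V)$ is an average over the $M^m$ index vectors $J'$.

Condition on $J$, on $\zeta$ and on the selected vectors $V_{j,J_j}$. If $J'$ agrees with $J$ exactly on $T$, its term has conditional mean $p_T(Z_T)$. Such $J'$ make up a fraction at most $M^{-|T|}$ of all index vectors. Jensen's inequality gives
$$
I(V;Z)\le\mathbb E\log\Big(1+\sum_{T\neq\emptyset}M^{-|T|}R_T\Big).
$$
Now use $\log(1+\sum x_T)\le\sum\log(1+x_T)$ and $\log(1+x)\le x^\lambda/\lambda$. ∎

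### A.2 Proof of Proposition 1

**Two simulators.** Suppose we are given vectors $x_{j,n}\in\mathbb R^N$ for $1\le j\le m$ and $0\le n\le M$. Form $X$ from those with $n\ge1$ together with $P-mM$ fresh Gaussian columns, in uniformly random order. Draw $J_j$ uniformly from $\{1,\dots,M\}$ and set
$$
Y^{(1)}=\sum_jv_jx_{j,J_j}+\xi,\qquad Y^{(0)}=\sum_jv_jx_{j,0}+\xi .
$$
If the $x_{j,n}$ are independent standard Gaussian vectors, then $(X,Y^{(1)})\sim\mathsf P_v$ and $(X,Y^{(0)})\sim\mathsf Q_v$.

**Part (i).** Apply Lemma 3 with $V_{j,n}=v_jx_{j,n}$ and $\zeta=\xi$. By Lemma 1,
$$
\mathbb ER_T^\lambda\le\Big(\frac{1+E_0}{1+\sum_{j\notin T}v_j^2}\Big)^{\lambda(1+\lambda)N/2}.
$$
The ratio in parentheses is at most $E_0/E_{|T|}$. For $|T|=m$ this uses $b=1$. Hence $I(V;Z)\le\Delta$, and Pinsker's inequality proves (i).

For part (ii) we run the same simulators on vectors made from an LWE challenge.

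**Vector samples.** Let $B\in\mathbb Z_q^{N\times\ell}$ be uniform. Consider a stream of vectors $\omega=Ba/q+e\bmod1$, each with a fresh uniform $a$ and a fresh $e\sim\mathcal N(0,\alpha^2I_N)$. We call this the *lattice stream*.

A test with advantage $\delta'$ between this stream and a uniform one gives an LWE test with advantage $\delta'/N$. To see this, replace the $N$ coordinates by uniform ones, one at a time. At the best step, put the LWE challenge in that coordinate and simulate the others using its public vectors $a$.

Let $\Lambda=\mathbb Z^N+q^{-1}B\mathbb Z^\ell$, so that $\det\Lambda\ge q^{-\ell}$. Given $B$, the point $Ba/q$ is uniform on $\Lambda/\mathbb Z^N$. The vectors $\omega$ are therefore independent, with density proportional to $\sum_{V\in\Lambda}\varphi_{\alpha^2}(\omega-V)$. Write $D_A$ for the law on $\Lambda$ proportional to $\varphi_A$.

**Lifting.** Fix $A\ge w$ and put $A'=A-\alpha^2\ge w/2$. We turn a stream into a vector $x$ as follows.

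1. Read $\omega$ and accept it with probability $\frac12\sum_{n\in\mathbb Z^N}\varphi_{A'}(\omega+n)$. By Lemma 2 this number lies in $[\frac14,1]$. Repeat until acceptance.
2. Draw $y\in\omega+\mathbb Z^N$ with probability proportional to $\varphi_{A'}(y)$.
3. Output $x=\varrho\,y/\sqrt{A'}+\sqrt{1-\varrho^2}\,G'$, where $G'$ is standard Gaussian and $\varrho^2=(1-\alpha^2)A/A'\le1$.

All computations factor over coordinates, so they are efficient. If $\omega$ has density $h$, then $y$ has density proportional to $\varphi_{A'}(y)h(y\bmod1)$. For the uniform stream, $x$ is therefore exactly standard Gaussian.

For the lattice stream, use the identity
$$\varphi_{A'}(y)\,\varphi_{\alpha^2}(y-V)=\varphi_A(V)\,\varphi_{\alpha^2A'/A}(y-A'V/A).$$
It shows that $y$ is distributed as $A'V/A+\mathcal N(0,\alpha^2A'A^{-1}I)$ with $V\sim D_A$. Consequently
$$
x=\sqrt{1-\alpha^2}\;V/\sqrt A+\alpha G,\tag{5}
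$$
where $V\sim D_A$ and $G\sim\mathcal N(0,I_N)$ are independent.

Let $\kappa=\sqrt w/b$. Generate each $x_{j,n}$ by this procedure with $A=A_j:=\kappa^2v_j^2\ge w$. On the uniform stream the two simulators produce $\mathsf P_v$ and $\mathsf Q_v$.

**The simulators on the lattice stream.** Fix $B$. Since $D_A$ is symmetric, we may absorb the sign of $v_j$ into $V_{j,n}$. By Eqn. 5,
$$
Y^{(1)}=\frac{\sqrt{1-\alpha^2}}{\kappa}\,Z+\alpha\sum_jv_jG_{j,J_j}+\xi,\qquad Z=\sum_jV_{j,J_j}.
$$
The analogous formula holds for $Y^{(0)}$, with $Z'=\sum_jV_{j,0}$.

Condition on everything except $\xi$ and delete the middle term. This changes each output law by at most $\alpha\|v\|\sqrt N/2$. The two outputs are then the same randomized function of $(V,Z)$ and of $(V,Z')$, where $V=(V_{j,n})_{n\ge1}$. Here $Z'$ is a copy of $Z$ that is independent of $V$. By Pinsker's inequality, the two original outputs are within
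$$
\alpha\|v\|\sqrt N+\sqrt{I(V;Z)/2}\tag{6}
$$
in total variation.

**Bounding the information.** We apply Lemma 3 with $\zeta=0$. By Lemma 2, $D_{A_j}(z)=e^{\pm1/(100m)}\det(\Lambda)\varphi_{A_j}(z)$. For $A,\tilde A\ge w$ we have
$$
\varphi_A(x)\varphi_{\tilde A}(z-x)=\varphi_{A+\tilde A}(z)\;\varphi_{A\tilde A/(A+\tilde A)}\Big(x-\frac{Az}{A+\tilde A}\Big),\qquad \frac{A\tilde A}{A+\tilde A}\ge\frac w2.
$$
So each convolution costs one more application of Lemma 2. It follows that a sum over any nonempty set of blocks has mass function $e^{\pm1/50}\det(\Lambda)\varphi_A$, where $A$ is the sum of the corresponding $A_j$.

Suppose $0<|T|<m$. Let $g$ be the function in Lemma 1 with variances $\sum_{j\in T}A_j$ and $\sum_{j\notin T}A_j$. Then
$$
\mathbb ER_T^\lambda\le e^{4/50}\det(\Lambda)^2\sum_{x,z\in\Lambda}g(x,z)\le2\,(E_0/E_{|T|})^{\lambda(1+\lambda)N/2},
$$
by Lemma 2 on $\Lambda\times\Lambda$ and by Lemma 1.

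Suppose $|T|=m$ and $\lambda\le\frac12$, and put $A=\kappa^2E_0$. Then $R_T=1/p_\emptyset(Z)$, and Lemma 2 gives
$$
\mathbb ER_T^\lambda=\sum_{z\in\Lambda}p_\emptyset(z)^{1-\lambda}\le2\,q^{\ell\lambda}(2\pi A)^{\lambda N/2}(1-\lambda)^{-N/2}\le2\,(32\pi A)^{\lambda N/2}.
$$
Since $32\pi A\le101A=E_0/E_m$, the previous bound holds in this case too. Lemma 3 now gives $I(V;Z)\le2\Delta$ for every $B$.

**Conclusion.** Stop each rejection loop after $P$ attempts. There are at most $2P$ loops, so each of the four output laws changes by at most $2P(3/4)^P$. By the triangle inequality and Eqn. 6, one of the two simulators, followed by the given test, distinguishes the two streams with advantage at least
$$\tfrac12\big(\delta-\sqrt\Delta-\alpha\|v\|\sqrt N-8P(3/4)^P\big).$$
Dividing by $N$ proves the stated bound.

For the last assertion, choose $C$ in Assumption 1 so large that $\alpha\|v\|\sqrt N\to0$. The condition $q^\ell\le2^N$ holds because $\ell\log q=O(k^{5/6})$. Since $v$ can be built into the circuit, the $o(1)$ bound is uniform over $v$. ∎

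### A.3 Proof of Theorem 1 and Corollary 1

Fix a small $\delta>0$. All auxiliary constants below are chosen before $\eta$, and the constants in $O(\eta)$ do not depend on $\eta$. The hypotheses give
$$L\to\infty,\qquad L\le k^{1/3},\qquad k/N=O(\eta),\qquad \sqrt N\le k\le e^{\eta L}\le P^{\eta^2}.$$
Since $f$ is uniformly continuous and integrable, it is bounded and vanishes at infinity.

#### Typical coefficients

Let $\mathcal G$ be the event that $|K-k|\le k^{0.6}$, that all $|U_i|\le k^2$, and that for every $u$ the count $\#\{i\in S:U_i\le u\}$ is within $k^{0.6}$ of its mean given $K$. By the Chebyshev, Markov and Dvoretzky–Kiefer–Wolfowitz inequalities, $\mathcal G$ holds w.h.p. In particular $\mathbb E[K;\mathcal G^c]=o(k)$.

On $\mathcal G$, uniformly in $u$,
$$
\#\{i\in S:U_i\le u\}=k\,(F(u)+o(1)),\tag{7}
$$
$$
\sum_{i\in S:\,U_i\le u}e^{2L(U_i-u)}=\frac k{2L}\,(f(u)+o(1)).\tag{8}
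$$
For Eqn. 8, the mean of the sum has the stated value because the level densities converge uniformly to the uniformly continuous $f$. The summand has total variation two as a function of $U_i$. Integration by parts therefore bounds the deviation from the mean by $2k^{0.6}=o(k/L)$.

#### Lower bounds

Call an interval $(u_1,u_2]$ *crowded* if, for some $\theta\in(0,1]$,
$$
F(u_2)-F(u)\ge(1+\theta)\,c\,(u_2-u)\qquad\text{for all }u\in[u_1,u_2].\tag{9}
$$

**Lemma 4.** *Let $(u_1,u_2]$ be crowded and let $\eta$ be small. Let $v$ consist of the coefficients with levels in this interval, with at most one omitted. Take $b=e^{Lu_1}$ and $\lambda_t=\theta/4$. Then $\Delta\to0$, uniformly on $\mathcal G$.*

*Proof.* Let $x_1>\dots>x_m$ be the levels in $v$ and put $x_{m+1}=u_1$. Eqn. 9 gives $f(u_2)\ge(1+\theta)c$. Choose $0<\delta_0<(u_2-u_1)/2$ so that $f\ge(1+3\theta/4)c$ on $[u_2-\delta_0,u_2]$. We claim that
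$$
\log\frac{E_0}{E_t}\le\frac{2Lt}{(1+\theta/2)ck}\qquad(1\le t\le m).\tag{10}
$$

First suppose $x_t\ge u_2-\delta_0$. For $s\le t$ apply Eqn. 8 at $u=x_s$. Levels below $u_1$ contribute at most $Ke^{-2L\delta_0}=o(k/L)$. Hence $s<m$ and
$$E_s\ge e^{2Lx_s}(1+\theta/2)\frac{ck}{2L}.$$
Summing the inequalities $\log(E_{s-1}/E_s)\le e^{2Lx_s}/E_s$ over $s\le t$ proves Eqn. 10.

Otherwise $y:=u_2-x_{t+1}\ge\delta_0$. By Eqns. 7 and 9, $t\ge k\big((1+\theta)cy-o(1)\big)$. Also
$$\log(E_0/E_t)\le2Ly+\log(101wm)\le2L(y+\eta).$$
These two bounds give Eqn. 10 when $\eta\le\theta\delta_0/8$.

By Eqns. 3 and 10, $(E_0/E_t)^{(1+\theta/4)N/2}\le P^{(1-\theta/6)t}$. Since $M\ge P/(2m)$,
$$
\Delta\le\frac4\theta\sum_{t\ge1}\big(2m^2P^{-\theta^2/24}\big)^t .
$$
This tends to zero because $m\le2P^{\eta^2}$. ∎

**Lemma 5.** *Let $(u_1,u_2]$ be crowded, let $\eta$ be small, and let $\hat\pi\in[0,1]^P$ satisfy $\mathbb E\sum_i\hat\pi_i=o(P)$. Suppose either that $u_1=0$, or that $\hat\pi$ is efficient and Assumption 1 holds. Then*
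$$
\mathbb E\sum_{i\in S:\,U_i\le u_2-\delta}\hat\pi_i=o(k).
$$
*The same conclusion holds for $u_2=0$, with no crowded interval and no efficiency requirement.*

*Proof.* Condition on a list of nonzero coefficient values that satisfies $\mathcal G$. Their positions are uniformly random and distinct. Fix a value $x$ of level at most $u_2-\delta$ and let $I$ be its position. Let $I'$ be an independent uniform index. Let $v$ consist of the other values with levels in $(u_1,u_2]$.

We modify the experiment in three steps. Each step changes $\mathbb E\hat\pi_I$ and $\mathbb E\hat\pi_{I'}$ by $o(1)$.

1. Draw the positions of the values outside $v$ independently and uniformly. This costs at most $K^2/P$ in total variation.
2. Replace $X\beta_v+\xi$ by independent $\mathcal N(0,(1+E_0)I_N)$ noise. Lemma 4 and Proposition 1 apply, because a test can add the remaining terms of $Y$ itself, run $\hat\pi$, and accept with probability $\hat\pi_I$ or $\hat\pi_{I'}$. If $u_1=0$ then $b=1$ and we use part (i). Otherwise we use part (ii).
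3. Delete $xX_I$ from $Y$. By Eqn. 8, $E_0\ge e^{2Lu_2}$. The cost is therefore at most $e^{-L\delta}\sqrt N\to0$.

In the final experiment $I$ is uniform and independent of the data, as is $I'$. So in the original experiment $\mathbb E\hat\pi_I\le P^{-1}\mathbb E\sum_i\hat\pi_i+o(1)$. Sum over the at most $2k$ choices of $x$ and average over the values.

For $u_2=0$, take $v$ empty, omit step 2, and use the noise $\xi$ in step 3. ∎

To bound the risk from below we may assume $\mathcal R(\hat\pi)\le1$. Then $\mathbb E\|\hat\pi\|^2\le4k$, so $\mathbb E\sum_i\hat\pi_i\le2\sqrt{kP}=o(P)$. Since $(1-\hat\pi_i)^2\ge1-2\hat\pi_i$, Lemma 5 gives
$$
\mathcal R(\hat\pi)\ge F(u_2-\delta)-o(1).\tag{11}
$$

*Lower bound in (a).* If $u_{\rm B}=0$, use Eqn. 11 with $u_2=0$. Otherwise let $u_2$ maximize $F(u)-(1+\theta)cu$ over $u\ge0$. These maximizers lie in $[0,1/c]$, and they tend to $u_{\rm B}$ as $\theta\downarrow0$ because $u_{\rm B}$ is unique. For small $\theta$ we thus have $u_2>\max(0,u_{\rm B}-\delta)$. The interval $(0,u_2]$ is crowded by the definition of $u_2$. Hence every estimator has risk at least $F(u_{\rm B}-2\delta)-o(1)$.

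*Part (c).* If $u_{\rm A}=0$ then $u_{\rm B}=0$ and the previous bound applies. Otherwise choose $u_2>u_{\rm A}-\delta$ with $f(u_2)>c$. By continuity, a short interval ending at $u_2$ is crowded. Hence every efficient estimator has risk at least $F(u_{\rm A}-2\delta)-o(1)$.

#### Upper bound in (a)

We construct an estimator by exhaustive search. Put
$$n(u)=k\,(F(u)-F(u_{\rm B})+\eta).$$
Call $\beta'\in\mathbb R^P$ *admissible* if both of the following hold:

- For every $u\ge u_{\rm B}$, it has at most $n(u)$ nonzero entries of magnitude at most $e^{Lu}$.
- $\|Y-X\beta'\|\le k\sqrt N e^{Lu_{\rm B}}$.

Let $\beta^+$ retain the entries of $\beta$ above level $u_{\rm B}$. Its residual is Gaussian with variance at most $1+Ke^{2Lu_{\rm B}}$ per coordinate. Together with Eqn. 7, this shows that $\beta^+$ is admissible w.h.p.

We claim that w.h.p. every admissible $\beta'$ satisfies
$$
\|\beta'-\beta^+\|<e^{L(u_{\rm B}+\delta)}.\tag{12}
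$$

Suppose this fails, and put $d=\beta'-\beta^+$ and $T={\rm supp}(\beta')\setminus S$. Consider the grid $y_j=u_{\rm B}+\delta+j\eta$ for $0\le j\le j_{\max}=\lceil2/(c\eta)\rceil$. Let $j$ be the largest index with $\|d\|\ge e^{Ly_j}$.

Every entry of $\beta'$ on $T$ has magnitude at most $\|d\|$. Hence $|T|\le n_j$, where $n_j=n(y_j+\eta)$ for $j<j_{\max}$ and $n_{j_{\max}}=(1+\eta)k$. Also $\|Xd\|\le2k\sqrt Ne^{Lu_{\rm B}}$.

The vector $d$ is supported on $S\cup T$, which has at most $4k$ elements. Its largest entry is therefore at least $\|d\|/(2\sqrt k)$ in magnitude. The corresponding column of $X_{S\cup T}$ lies within distance
$$4k^{3/2}\sqrt N\,e^{-L(y_j-u_{\rm B})}\le e^{-L(y_j-u_{\rm B}-3\eta)}$$
of the span of the other columns.

For a fixed $T$ and a fixed column, this distance is the norm of a standard Gaussian vector in at least $N-4k$ dimensions. A union bound over $T$ and the column gives probability at most
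$$
4k\,(P+1)^{n_j}e^{-L(y_j-u_{\rm B}-3\eta)(N-4k)}=P^{\,k\,[\,n_j/k-c(y_j-u_{\rm B})+O(\eta)\,]}.
$$
For $j<j_{\max}$ the bracket equals $\Phi(y_j)-\Phi(u_{\rm B})+O(\eta)$. For $j=j_{\max}$ it is at most $-1+O(\eta)$. Since $\sup_{u\ge u_{\rm B}+\delta}\Phi(u)<\Phi(u_{\rm B})$, all of these finitely many brackets are negative for small $\eta$. This proves Eqn. 12.

Choose any admissible $\beta'$ and put $S_{\rm B}=\{i:|\beta'_i|>e^{L(u_{\rm B}+\delta)}\}$. If there is none, put $S_{\rm B}=\emptyset$. Then $|S_{\rm B}|\le2k$ always, and w.h.p.
$$
\{i\in S:U_i>u_{\rm B}+2\delta\}\subseteq S_{\rm B}\subseteq S.\tag{13}
$$
The PIPs minimize the risk, so $\mathcal R({\rm PIP})\le F(u_{\rm B}+2\delta)+o(1)$.

#### Part (b)

First run Algorithm 1 with its search restricted to $S$. This produces at most $K+1$ residuals, all independent of the columns outside $S$. The probability that any of those columns passes the threshold against any of these residuals is at most $(K+1)/k^2$. So w.h.p. the actual run equals the restricted run, and there are no false positives.

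Choose $\theta>0$ with $f\le(1-\theta)c$ on $[u_{\rm A}+\delta,\infty)$. Set
$$
S_+=\{i\in S:U_i>u_{\rm A}+\delta\},\qquad W=\frac{(1-\theta/2)ck}{2L},\qquad n_0=\Big\lceil\frac{\theta ck}{8L}\Big\rceil .
$$
Let $R=S\setminus\hat S$ be the current set of missed covariates. We show that the run does not stop in either of two cases.

- **Case 1:** $|R\cap S_+|\ge n_0$. Let $H$ index the $n_0$ entries of $\beta_R$ of largest magnitude. Eqn. 8, applied at the lowest level in $H$, gives $\|\beta_{R\setminus H}\|^2\le W\|\beta_H\|^2/n_0$.
- **Case 2:** $\emptyset\ne R\subseteq S_+$ and $|R|<n_0$. Let $H=R$.

In both cases
$$|H|\le n_0,\qquad \|\beta_R\|\ge e^{L\delta},\qquad \|\beta_H\|^2\ge\frac{n_0}{n_0+W}\|\beta_R\|^2 .$$
The ratio $n_0/(n_0+W)$ is bounded below by a positive constant.

The singular values of an $N\times K$ standard Gaussian matrix lie within $\sqrt K+x$ of $\sqrt N$ with probability at least $1-2e^{-x^2/2}$ (Davidson and Szarek, 2001). So w.h.p. the eigenvalues of $X_S^\top X_S/N$ lie in $[1-\vartheta,1+\vartheta]$ with $\vartheta=O(\sqrt\eta)$. Also $\|\xi\|\le2\sqrt N$ w.h.p.

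Let $\Pi$ be the projection onto the orthogonal complement of the columns $X_{\hat S}$. The Schur complement $X_R^\top\Pi X_R/N$ has its eigenvalues in the same interval. Since $r=\Pi(X_R\beta_R+\xi)$,
$$
\|X_H^\top r\|\ge N\big(\|\beta_H\|-\vartheta\|\beta_R\|-3\big),\qquad\|r\|\le\sqrt N\big((1+\vartheta)\|\beta_R\|+2\big).
$$
Therefore
$$
\max_{i\in H}\frac{\langle X_i,r\rangle^2}{\|r\|^2}\ge\big(1-O(\sqrt\eta)\big)\frac N{n_0+W}=\big(1-O(\sqrt\eta)\big)\frac{2\log P}{1-\theta/4}.
$$
For small $\eta$ this exceeds $2\log(Pk^2)$.

Thus w.h.p. the algorithm misses fewer than $n_0=o(k)$ members of $S_+$. Since its output always has size at most $2k$, its risk is at most $F(u_{\rm A}+\delta)+o(1)$. If $S_+=S$, it returns $S$ exactly.

Parts (a), (b) and (c) now follow by taking $\delta$ small, because $F$ is continuous.

#### Part (d)

If $u_{\rm B}<u_{\rm A}$ then $F(u_{\rm B})<F(u_{\rm A})$. Choose $\delta$ so that
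$$\mu:=F(u_{\rm A}-2\delta)-F(u_{\rm B}+2\delta)>0.$$
Call a model *good* if it has size at most $2k$ and contains at least $\mu k/2$ relevant covariates of level at most $u_{\rm A}-2\delta$.

Let $\gamma'$ be a posterior draw. The pair $(\mathcal D,\gamma')$ has the same law as $(\mathcal D,\gamma)$. So w.h.p. $\gamma'$ has size at most $2k$ and contains $S_{\rm B}$. By Eqn. 13, $\gamma'$ is good w.h.p.

Now take an efficient sampler, and replace its output by the empty model whenever its size exceeds $2k$. Apply Lemma 5 with the interval from part (c). By Markov's inequality, the output is good with probability $o(1)$.

Both draws are independent of $\beta$ given $\mathcal D$. The difference between these two probabilities is therefore a lower bound on the expected total variation distance. ∎

#### Proof of Corollary 1

Here $F(0)=0$, so $c>c_{\rm B}$ makes $u_{\rm B}=0$ the unique maximizer of $\Phi$. Take $2\delta<u_0$. Then w.h.p. every level exceeds $2\delta$, and Eqn. 13 gives $S_{\rm B}=S$. The expected posterior mass of the model $S_{\rm B}$ equals $\Pr(S_{\rm B}=S)$, so the posterior concentrates on the true model.

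If $c>c_{\rm A}$, then $u_{\rm A}=0$ and $S_+=S$ w.h.p. Algorithm 1 then returns the true model.

If $c<c_{\rm A}$, then $u_{\rm A}>0=u_{\rm B}$ and part (d) applies. Its proof did not use the condition $f<c$ on $(u_{\rm A},\infty)$, so no value of $c$ is excluded. ∎

### A.4 Proof of Theorem 2

For $i\in S$ write $g_i=\sqrt\tau\,\beta_i$, a standard Normal variable.

#### Part (a)

W.h.p. we have $K\le(1+\epsilon/2)k$, $\|\xi\|\le2\sqrt N$ and $\min_i|g_i|\ge1/P$. The last bound gives $|\beta_i|\ge P^{4/\epsilon}$ on $S$.

Any $T\ne S$ with $|T|\le K$ omits a relevant covariate. Given $\beta$ and $X_T$, the residual of $Y$ on $X_T$ is an isotropic Gaussian vector in at least $\epsilon k/2$ dimensions, with standard deviation at least $P^{4/\epsilon}$. Its norm is at most $2\sqrt N$ with probability at most
$$(2\sqrt N\,P^{-4/\epsilon})^{\epsilon k/2}\le P^{-3k/2}.$$
There are at most $(P+1)^{5k/4}$ such sets $T$. So w.h.p. $S$ is the unique smallest set with residual norm at most $2\sqrt N$. As in Corollary 1, the existence of a consistent estimator implies that the posterior concentrates on $S$.

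#### Part (b)

The scores $z_i$ with $i\notin S$ are standard Normal, and so are all scores for null data. Their largest magnitude is w.h.p. below $\sqrt{2\log P}$.

Put $A=1+\|\beta\|^2$. Gaussian conditioning on $(\beta,Y)$ gives
$$
z_S=\frac{\|Y\|}A\,\beta_S+\Big(I-\frac{\beta_S\beta_S^\top}A\Big)^{1/2}G,
$$
where $G$ is standard Gaussian and independent of $(\beta,Y)$. The matrix square root equals $I-a\,gg^\top/\|g\|^2$ for some $a\in[0,1]$.

We have $\|Y\|^2/A\sim\chi^2_N$, $A\tau=(1+o_p(1))k$ and $\langle g,G\rangle/\|g\|^2=O_p(k^{-1/2})$. Hence
$$z_S=G+(1+o_p(1))\sqrt{N/k}\;g,$$
where the $o_p(1)$ term is a scalar.

The variables $G_i+\sqrt{N/k}\,g_i$ are independent $\mathcal N(0,1+N/k)$, and $\max_i|g_i|=O_p(\sqrt{\log k})$. Therefore
$$\max_{i\in S}z_i^2=(2+o_p(1))(1+N/k)\log k.$$
Finally,
$$(1+N/k)\log k\ge\log P+\epsilon\log(P/k)\ge(1+\epsilon/2)\log P,$$
which proves (b).

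#### Part (c)

We first replace the bulk of the coefficients by noise, using Proposition 1. That noise then hides the remaining coefficients statistically, by the following lemma.

**Lemma 6.** *Let $Y=xX_I+\zeta$, where $I$ is a uniform index and $\zeta\sim\mathcal N(0,AI_N)$. For $\lambda\in(0,1]$ put*
$$\Psi(x)=P^{-\lambda/(1+\lambda)}\exp\Big(\frac{\lambda Nx^2}{2A}\Big).$$
*Then $(X,Y)$ is within $2\Psi(x)$ in total variation of the product of its marginals. Any estimator of $I$ is correct with probability at most $\Psi(x)$.*

*Proof.* Work under the product law and put $p=1+\lambda$. The likelihood ratio is $P^{-1}\sum_i\mathcal L_i$, where $\mathcal L_i=\varphi_A(Y-xX_i)/\varphi_{A+x^2}(Y)$. Given $Y$, the $\mathcal L_i$ are independent with mean one. By Lemma 1,
$$\|\mathcal L_i\|_p\le(1+x^2/A)^{\lambda N/2}\le\exp\big(\lambda Nx^2/(2A)\big).$$

For independent centered variables and $1\le p\le2$, von Bahr and Esseen (1965) prove $\mathbb E|\sum W_i|^p\le2\sum\mathbb E|W_i|^p$. Apply this given $Y$, and use $\mathbb E|\mathcal L_i-1|^p\le2\,\mathbb E\mathcal L_i^p$. The total variation distance is then at most
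$$\frac1{2P}(4P)^{1/p}\|\mathcal L_1\|_p\le2\Psi(x).$$
The success probability of an estimator is at most $P^{-1}\mathbb E\max_i\mathcal L_i\le P^{1/p-1}\|\mathcal L_1\|_p\le\Psi(x)$. ∎

**The bulk.** Mark each relevant covariate independently with probability $\delta=\epsilon^2/10$. The marks are not part of the data. Let $v$ consist of the unmarked coefficients with
$$1/\log k\le|g_i|\le(\log k)^{1/4},$$
and put $b=\tau^{-1/2}/\log k$. By the law of large numbers, w.h.p. both $m$ and $\tau E_0$ equal $(1-\delta+o(1))k$. Condition on values and marks with this property.

We check that $\Delta\to0$ at sample size $N'=\lfloor N_*\rfloor\ge k$. Indistinguishability at any smaller sample size follows by discarding rows. Put $t_0=k/(4\sqrt{\log k})$.

- **Range $t\le t_0$.** Take $\lambda_t=1$. The $t$ largest entries carry a fraction at most $2t\sqrt{\log k}/k\le\frac12$ of $E_0$. Hence
$$(E_0/E_t)^{N'}\le\exp\big(O(t\log P/\sqrt{\log k})\big)=P^{o(t)}.$$
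Since $m/M=O(P^{-2\epsilon})$, the $t$-th term of Eqn. 4 is at most $P^{-\epsilon t}$.
- **Range $t_0<t\le0.9m$.** Here $E_0/E_t=O(\log^2k)$, so
$$(E_0/E_t)^{N'}=\exp\big(O(k\log P\,\log\log k/\log k)\big)=P^{o(t)}.$$
- **Range $t>0.9m$.** Here $t\ge0.87k$ and $E_0/E_t\le E_0/E_m=k^{1+o(1)}$. Hence
$$(E_0/E_t)^{3N'/4}\le M^{(3/4+o(1))k}\le M^{0.9t}.$$

In the last two ranges take $\lambda_t=\frac12$. The bracket in Eqn. 4 is then at most $M^{-t/10}$, so these terms sum to at most $2^{m+1}M^{-t_0/20}$. This tends to zero because $\log M/\sqrt{\log k}\to\infty$. Thus $\Delta\to0$.

Let $x_1,x_2,\dots$ be the coefficients outside $v$. At a cost of $K^2/P=o(1)$, draw their positions $I_1,I_2,\dots$ independently and uniformly. By Proposition 1(ii), no efficient test can distinguish the data from
$$
Y=\sum_jx_jX_{I_j}+\zeta,\qquad\zeta\sim\mathcal N(0,AI_N),\quad A=1+E_0.\tag{14}
$$
This holds even if the test is given the $I_j$, because the reduction draws them itself.

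**The remaining coefficients.** Use Lemma 6 with $\lambda=(1+\epsilon)k/N_*$. This is at most one because $k\le P^{1/2-\epsilon}$. We have $\lambda N\le(1-\epsilon^2)k$ and $\tau A\ge(1-2\delta)k$. Also
$$
\frac{\lambda}{1+\lambda}\log P=\frac{(1+\epsilon)\log k\,\log P}{\log P+\epsilon\log k}\ge(1+\epsilon/3)\log k .
$$
It follows that
$$
\sum_j\Psi(x_j)\le k^{-1-\epsilon/3}\sum_{i\in S}\exp\big((1-\epsilon^2/2)g_i^2/2\big).
$$
The last sum has unconditional mean $\sqrt2\,k/\epsilon$. So w.h.p. over the values, $\sum_j\Psi(x_j)=o(1)$.

**Detection.** In Eqn. 14, replace the terms $x_jX_{I_j}$ by independent $\mathcal N(0,x_j^2I_N)$ vectors, one at a time. The two laws in step $j$ arise from the two laws in Lemma 6 by adding the same further terms. The step therefore costs at most $2\Psi(x_j)$.

At the end, $Y\sim\mathcal N(0,(1+\|\beta\|^2)I_N)$ is independent of $X$. Averaging over the values gives null data. This proves the first claim.

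**Selection.** Let $\hat\imath$ be the output of an efficient algorithm. Under Eqn. 14, Lemma 6 gives $\Pr(\hat\imath=I_j)\le\Psi(x_j)$, even if all the other positions are revealed. So $\hat\imath\in\{I_1,I_2,\dots\}$ with probability $o(1)$.

A test that is given the $I_j$ can check this event. It therefore has probability $o(1)$ for the actual data as well. The $I_j$ include every marked covariate, and the marks are independent of $(\mathcal D,\beta)$ given $S$. Hence $\delta\Pr(\hat\imath\in S)=o(1)$, which proves the second claim. ∎
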